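\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=25mm,bottom=30mm,left=30mm,right=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathbb M}
\newcommand{\bM}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\DSG}{\operatorname{DSG}}
\newcommand{\Cl}{\operatorname{Cl}}
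\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Weak Dixmier semigroups and Popa's bicentralizer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Popa proved that a separable amenable von Neumann subalgebra of an ultraproduct of finite factors equals its relative bicommutant. He conjectured that this characterizes amenability, and in particular that the hyperfinite factor is the only separable $\rm II_1$ factor with $(M'\cap M^\omega)'\cap M^\omega=M$. We disprove both forms of the conjecture. Non-amenable factors with this property exist in types $\rm II_1$, $\rm II_\infty$ and $\rm III_\lambda$ for $0<\lambda\leq1$, and every infinite-dimensional ultraproduct of finite factors contains a free group factor that equals its bicommutant. The proofs rest on a criterion in terms of weak Dixmier semigroups. This criterion also shows that, after stabilization by an abelian algebra, the bicommutant condition characterizes the Haagerup property. For embeddings given by finite quotients of a group, it characterizes coarse embeddability into Hilbert space.
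\end{abstract}

\section{Introduction}

The \emph{weak Dixmier semigroup} $\DSG(N\subset M)$ of an inclusion of von Neumann algebras is the closed convex hull of the maps $\Ad(u)$, $u\in\cU(N)$, in the point $\sigma$-weak topology. Many structural questions come down to deciding which maps it contains. For $N\subset\B(H)$, it contains a conditional expectation onto $N'$ exactly when $N$ is amenable \cite{Sc63,Co76}. Marrakchi \cite{Ma21} proved that it contains a conditional expectation onto $N'\cap M$ whenever $N\subset M$ is with expectation. Isono \cite{Is25} obtained a version for operator valued weights, and showed that maps in this semigroup can take the place of sequences of unitaries in Popa's intertwining theory.

Averaging is more delicate when the unitaries have to satisfy an asymptotic commutation relation. The two \emph{bicentralizer problems} are of this kind. In Connes' problem, the unitaries asymptotically commute with a state on a type $\rm III_1$ factor. Haagerup \cite{Ha87} reformulated it as a weak relative Dixmier property. It was recently solved by Houdayer and Marrakchi \cite{HM26}, and Zhou \cite{Zh26} gave a second proof through Haagerup's reformulation. In Popa's problem, the unitaries asymptotically commute with a given algebra, and the elements to be averaged lie in an ultraproduct. This second problem is the subject of the present paper.

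Let $\omega$ be a free ultrafilter on $\N$ and $\bM=\prod_\omega M_n$ an ultraproduct of finite factors. We call a von Neumann algebra \emph{separable} if its predual is separable. We say that a von Neumann subalgebra $B\subset\bM$ has the \emph{bicommutant property} if
\[
(B'\cap\bM)'\cap\bM=B .
\]
Popa proved that all separable amenable subalgebras have this property, and he conjectured that no other separable subalgebra does \cite[Section 2]{Po14}. In the principal case $M\subset M^\omega$, the conjecture says that the hyperfinite factor $R$ is the only separable $\rm II_1$ factor that can be recovered as the commutant of its central sequences.

The familiar non-amenable factors support the conjecture. For example, if $M$ has a full $\rm II_1$ tensor factor $N$, then Connes' spectral gap theorem \cite{Co76} forces $M'\cap M^\omega$ to commute with all of $N^\omega$. Our main result shows that the conjecture is nevertheless false. In the infinite case, $M^\omega$ denotes the Ocneanu ultrapower.

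\begin{thmA}\label{thmA}
There is an outer action of the free group $\F_2$ on $R$ such that the non-amenable $\rm II_1$ factor $M=R\rtimes\F_2$ satisfies
\[
(M'\cap M^\omega)'\cap M^\omega=M
\]
for every free ultrafilter $\omega$ on $\N$. There are also separable non-amenable factors with this property of type $\rm II_\infty$ and of type $\rm III_\lambda$ for every $0<\lambda\leq1$.
\end{thmA}

The list of types is complete, since the ultrapower of a type $\rm III_0$ factor has a nontrivial center \cite[Theorem 6.18]{AH14}. The conjecture also fails among group factors; see Example \ref{exa-group}.

To describe our method, we introduce a stronger property. Put $A=L^\infty([0,1])$. We say that $B\subset\bM$ has the \emph{stable bicommutant property} if
\[
(B'\cap\bM)'\cap\prod\nolimits_\omega(M_n\ovt A)=B\ovt A^\omega .
\]
Intersecting both sides with $\bM$, we see that it implies the bicommutant property. The $\rm II_1$ factor of Theorem \ref{thmA} has the stable property as well.

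Following the approach of \cite{Is25}, we replace sequences of unitaries by elements of weak Dixmier semigroups. Write $(a_n)_n$ for a sequence representing $a\in\bM$. Given finite sets $F,F'\subset B$, a number $\eps>0$, and $y$ in the unit ball $(M_n)_1$, consider the following inequalities for a map $\Phi\in\DSG(M_n\subset M_n)$:
\begin{equation}\label{eq-main}
\sum_{a\in F}\|\Phi(a_n)-a_n\|_2\leq\eps,\qquad
\|\Phi(y)\|_2^2\leq\eps+\sum_{b\in F'}|\langle y,b_n\rangle|^2 .
\end{equation}
Here and below, ``for almost every $n$'' means for all $n$ in a set belonging to $\omega$.

\begin{thmA}\label{thmB}
Let $B\subset\bM$ be a separable von Neumann subalgebra.
\begin{enumerate}
\item It has the bicommutant property if and only if for all $F$ and $\eps$ there is $F'$ such that, for almost every $n$ and every $y\in(M_n)_1$, some $\Phi$ satisfies \eqref{eq-main}.
\item It has the stable bicommutant property if and only if the same holds with $\Phi$ independent of $y$.
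\end{enumerate}
\end{thmA}

For $R\subset R^\omega$, one can take $\Phi$ to be the conditional expectation onto a large matrix subalgebra. The inequalities \eqref{eq-main}, however, only call for maps that are \emph{compact} on $L^2$. To prove Theorem \ref{thmA}, we construct a non-amenable factor on which the identity is approximated by compact maps, each of which is a weak limit of inner automorphisms. This is done in Proposition \ref{prop-inner}.

\subsection*{Application 1: Free group factors in ultraproducts}

In Theorem \ref{thmA} we are free to choose the ambient ultraproduct. One may still ask whether the conjecture holds in $R^\omega$ or in ultraproducts of matrix algebras. It fails in all of them, and the failure is related to coarse geometry.

\begin{thmA}\label{thmC}
The following assertions hold.
\begin{enumerate}
\item Let $M_n$ be finite factors with $\lim_{n\to\omega}\dim M_n=\infty$. Then $\prod_\omega M_n$ contains a copy of $L\F_2$ with the stable bicommutant property.
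\item Let $q_n\colon\Gamma\to G_n$ be finite quotients of a finitely generated group such that, for each $g\neq e$, we have $q_n(g)\neq e$ for all large $n$. Fix trace preserving embeddings $LG_n\subset R$, and embed $L\Gamma\subset R^\omega$ by $u_g\mapsto(u_{q_n(g)})_n$. This inclusion has the stable bicommutant property for every free ultrafilter $\omega$ if and only if the Cayley graphs of the groups $G_n$ embed coarsely into Hilbert space, uniformly in $n$.
\end{enumerate}
\end{thmA}

The finite quotients used for item (1) are those of Arzhantseva, Guentner and \v Spakula \cite{AGS12}, who introduced them to separate coarse embeddability from property A.

\subsection*{Application 2: The Haagerup property}

Our last theorem identifies the property that takes the place of amenability in the stable form of the conjecture.

\begin{thmA}\label{thmD}
For a separable $\rm II_1$ factor $B$, the following conditions are equivalent.
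\begin{enumerate}
\item The factor $B$ has the Haagerup property.
\item There is a separable $\rm II_1$ factor $M\supset B$ such that $B\subset M^\omega$ has the stable bicommutant property.
\item Some embedding of $B$ into an ultraproduct of finite factors has the stable bicommutant property.
\end{enumerate}
\end{thmA}

\noindent\textbf{Comment on item (3).}
Amenability is recovered when ``some embedding'' is replaced by ``every embedding''; see Remark \ref{rem-every}. We use the stabilization in the proof of $(3)\Rightarrow(1)$, and we do not know whether the bicommutant property alone implies the Haagerup property.

\tableofcontents

\section{Preliminaries}

Let $M$ be a von Neumann algebra with a faithful normal state $\varphi$. We write $\langle x,y\rangle=\varphi(y^*x)$ and $\|x\|_2=\langle x,x\rangle^{1/2}$, and we denote the centralizer by $M_\varphi$. Finite factors always carry their trace $\tau$. The state preserving conditional expectation onto a subalgebra $N$ is denoted by $E_N$. Positive definite functions on groups are normalized to take the value $1$ at the identity.

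\subsection{Ultraproducts}\label{subsec-ultra}

We refer to \cite{Oc85,AH14} for ultraproducts. In order to treat all types at once, we work in either of the following two settings.
\begin{itemize}
\item[(T)] Each $M_n$ is a finite factor with trace $\varphi_n$, the subalgebra $B\subset\bM=\prod_\omega M_n$ is separable, and $A$ is either $\C$ or $L^\infty([0,1])$.
\item[(U)] We have $(M_n,\varphi_n)=(M,\varphi)$ for all $n$, where $M$ is separable, and $\bM=M^\omega$, $B=M$, $A=\C$.
\end{itemize}
In both cases we put $\bM_A=\prod_\omega(M_n\ovt A)$. There is a state preserving conditional expectation from $\bM_A$ onto $B\ovt A^\omega$. Elements of the unit ball will always be represented by sequences of contractions.

Every sequence of unitaries $u_n\in(M_n)_{\varphi_n}$ defines a unitary in the centralizer of $\bM$. Let $\cG$ be the group of those unitaries of this form that commute with $B$. In setting (T), we have $\cG=\cU(B'\cap\bM)$. In setting (U), the group $\cG$ lies in Connes' asymptotic centralizer $M_\omega=(M'\cap M^\omega)_{\varphi^\omega}$.

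\subsection{Weak Dixmier semigroups}

We abbreviate $\cD(M)=\DSG(M_\varphi\subset M)$. This is a compact convex set of $\varphi$-preserving ucp maps, and it is closed under composition \cite[Subsection 2.2]{Is25}. Each $\Phi\in\cD(M)$ extends to a contraction on $L^2(M)$, which we denote by the same letter. The topology of $\cD(M)$ coincides with the weak operator topology of these contractions.

For $y\in M\ovt A$, put
\[
\cE_\Phi(y)=\|y\|_2^2-\Re\langle(\Phi\otimes\id)(y),y\rangle .
\]
This is a continuous affine function of $\Phi$ with values in $[0,2\|y\|_2^2]$. For $u\in\cU(M_\varphi)$, we have
\[
\cE_{\Ad(u)}(y)=\tfrac12\|uyu^*-y\|_2^2 .
\]
We will use the tracial case of the weak relative Dixmier property in the following form; see, for example, \cite[Lemma 3.10]{Is25}.

\begin{lem}\label{lem-Dixmier}
Let $Q\subset N$ be tracial von Neumann algebras. Then $E_{Q'\cap N}\in\DSG(Q\subset N)$. In particular, $E_{Q'\cap N}(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{uxu^*\mid u\in\cU(Q)\}$ for each $x\in N$.
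\end{lem}

\subsection{Positive definite functions}

Let $\rho$ be a unitary representation of a group $\Gamma$ on a Hilbert space $K$ of finite dimension $d$. The complex Clifford algebra $\Cl(K)\simeq\M_{2^d}$ of the underlying real space is generated by self-adjoint elements $c(\xi)$, depending real linearly on $\xi\in K$, such that
\[
c(\xi)c(\eta)+c(\eta)c(\xi)=2\Re\langle\xi,\eta\rangle .
\]
The group acts on it by $\alpha_g(c(\xi))=c(\rho(g)\xi)$. If $\|\xi\|=1$, then $v=c(\xi)$ is a self-adjoint unitary and
\begin{equation}\label{eq-Clifford}
\tau(v\alpha_g(v))=\Re\langle\rho(g)\xi,\xi\rangle .
\end{equation}
Clifford algebras were used in this way to produce asymptotically invariant sequences in \cite[Chapter 2]{CCJJV01}, and to dilate Fourier multipliers in \cite{Ri08}.

The next lemma is the construction of \cite{AGS12}. We include a proof of the form that we need. On a quotient of a finitely generated group, $|\cdot|$ denotes the word length for the image of the given generating set.

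\begin{lem}\label{lem-AGS}
For each $n\geq1$, there are a finite quotient $q_n\colon\F_2\to G_n$ and a function $\ell_n\colon G_n\to[0,\infty)$ such that
\begin{enumerate}
\item $e^{-t\ell_n}$ is positive definite for all $t>0$;
\item $\ell_n(q_n(g))=|g|$ for all $g\in\F_2$ with $|g|\leq n$;
\item $\ell_n(h)\geq\min\{|h|,n\}$ for all $h\in G_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $s_1,s_2$ be the free generators. By residual finiteness, there is a finite quotient $\F_2\to H$, $g\mapsto\bar g$, in which no nontrivial word of length at most $n$ becomes trivial. Its Cayley graph has edge set $H\times\{1,2\}$, where $(x,i)$ joins $x$ to $x\bar s_i$, and it has no cycle of length at most $n$.

Let $V$ be the group of all sets of edges under symmetric difference, with the left translation action of $H$. Define
\[
q_n\colon\F_2\to V\rtimes H,\qquad q_n(s_i)=(\{(e,i)\},\bar s_i).
\]
Let $G_n$ be the image, and put $\ell_n(c,x)=\#c$. Then $q_n(g)=(c_g,\bar g)$, where $c_g$ is the set of edges traversed an odd number of times by the path from $e$ labelled by $g$.

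We have $\ell_n((c,x)^{-1}(c',x'))=\#(c\,\triangle\,c')$. The kernel $e^{-t\#(c\triangle c')}$ is a product, over the edges, of positive definite kernels on a two-point set. This gives (1). A reduced path of length at most $n$ repeats no edge, which gives (2).

For (3), let $h=q_n(g)$ and assume that $\ell_n(h)\leq n$. Then $c_g$ is a forest. Its vertices of odd degree are $e$ and $\bar g$ if $\bar g\neq e$, and there are none if $\bar g=e$. Every tree with an edge has at least two leaves, so $c_g$ is a simple path from $e$ to $\bar g$, possibly empty. The label $g'$ of this path satisfies $q_n(g')=h$ and $|g'|=\ell_n(h)$. Hence $|h|\leq\ell_n(h)$.
\end{proof}

\section{Averaging in ultraproducts}

Throughout this section we are in setting (T) or (U). Fix a sequence $(b^j)_{j\geq1}$ in $B$ whose linear span is $\|\cdot\|_2$-dense, together with representing sequences $(b^j_n)_n$. Let $F_k$ be the finite family $(kb^1,\ldots,kb^k)$.

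We say that \emph{condition $(\ast_A)$} holds if for every finite set $F\subset B$ and every $\eps>0$, there is a finite set $F'\subset B$ such that the following is true for almost every $n$:
\begin{itemize}
\item when $A=\C$, for each $y\in(M_n)_1$ there is $\Phi\in\cD(M_n)$ satisfying \eqref{eq-main};
\item when $A=L^\infty([0,1])$, there is $\Phi\in\cD(M_n)$ satisfying \eqref{eq-main} for all $y\in(M_n)_1$.
\end{itemize}
Since $\eps$ is arbitrary, this condition does not depend on the choice of representing sequences.

\subsection{A Poincar\'e inequality}

The first lemma turns commutation with $\cG$ into an inequality that holds on the entire weak Dixmier semigroup.

\begin{lem}\label{lem-Poincare}
Let $x\in(\bM_A)_1$ commute with $\cG$, and let $\delta>0$. Then there is $k$ such that, for almost every $n$,
\begin{equation}\label{eq-Poincare}
\cE_\Phi(x_n)\leq\delta+\sum_{a\in F_k}\cE_\Phi(a_n)\quad\text{for all }\Phi\in\cD(M_n).
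\end{equation}
\end{lem}
\begin{proof}
Both sides are continuous and affine in $\Phi$, so it suffices to treat $\Phi=\Ad(u)$ with $u\in\cU((M_n)_{\varphi_n})$. Let $W_k$ be the set of $n\geq k$ for which \eqref{eq-Poincare} fails for some such $u$. The sets $W_k$ decrease and have empty intersection. Suppose that they all belong to $\omega$.

For $n\in W_k\setminus W_{k+1}$, choose a unitary $u_n$ witnessing $n\in W_k$. For $n\notin W_1$, put $u_n=1$. Then for $n\in W_k$ we have
\[
2\geq\cE_{\Ad(u_n)}(x_n)>\delta+k^2\sum_{j\leq k}\cE_{\Ad(u_n)}(b^j_n).
\]
It follows that $u=(u_n)_n$ commutes with every $b^j$. Since $\Ad(u)$ is isometric for $\|\cdot\|_2$, we get $u\in\cG$. On the other hand, $\|uxu^*-x\|_2^2\geq2\delta$, which contradicts the assumption on $x$.
\end{proof}

\begin{prop}\label{prop-sufficient}
If condition $(\ast_A)$ holds, then $\cG'\cap\bM_A=B\ovt A^\omega$.
\end{prop}
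\begin{proof}
Let $x\in\cG'\cap\bM_A$. After subtracting its conditional expectation and rescaling, we may assume that $x$ is a contraction orthogonal to $B\ovt A^\omega$. We show that $x=0$.

Fix $\delta>0$ and take $k$ as in Lemma \ref{lem-Poincare}. Let $\eps>0$ and apply $(\ast_A)$ to $F=F_k$. For $b\in F'$, put $f^b_n=(\varphi_n\otimes\id)(b_n^*x_n)\in A$. For almost every $n$, we obtain $\Phi_n\in\cD(M_n)$ that satisfies the first inequality of \eqref{eq-main} and
\[
\|(\Phi_n\otimes\id)(x_n)\|_2^2\leq\eps+\sum_{b\in F'}\|f^b_n\|_2^2 .
\]
When $A=\C$, this is \eqref{eq-main} for $y=x_n$. When $A=L^\infty([0,1])$, it follows by integration if $x_n$ is a step function with values in $(M_n)_1$, and in general by Kaplansky's density theorem.

The element $f^b=(f^b_n)_n\in A^\omega$ satisfies $\|f^b\|_2^2=\langle x,b\otimes f^b\rangle=0$. Therefore
\[
\lim_{n\to\omega}\cE_{\Phi_n}(x_n)\geq\|x\|_2^2-\eps^{1/2}.
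\]
Since $\cE_{\Phi_n}(a_n)\leq\|a_n\|_2\|\Phi_n(a_n)-a_n\|_2$, inequality \eqref{eq-Poincare} gives
\[
\|x\|_2^2-\eps^{1/2}\leq\delta+\eps\max_{a\in F_k}\|a\|_2 .
\]
Letting $\eps\to0$ and then $\delta\to0$, we get $x=0$.
\end{proof}

\begin{cor}\label{cor-compact}
Let $B\subset M$ be separable von Neumann algebras and $\varphi$ a faithful normal state on $M$. Suppose that there are $\Phi_j\in\cD(M)$ that are compact on $L^2(M)$, vanish on $L^2(M)\ominus L^2(B)$, and satisfy $\|\Phi_j(a)-a\|_2\to0$ for all $a\in B$.
\begin{enumerate}
\item If $M$ is a finite factor and $\varphi=\tau$, then $B\subset M^\omega$ has the stable bicommutant property.
\item If $B=M$, then $(M_\omega)'\cap M^\omega=M$. In particular, $(M'\cap M^\omega)'\cap M^\omega=M$.
\end{enumerate}
\end{cor}
\begin{proof}
We represent elements of $B$ by constant sequences. Given $F$ and $0<\eps\leq1$, choose $\Phi=\Phi_j$ satisfying the first inequality of \eqref{eq-main}. By compactness, there is a finite orthonormal set $F'\subset B$ such that the projection $p$ onto its span satisfies $\|\Phi(1-p)\|\leq\eps/3$ on $L^2(M)$. For every $y\in(M)_1$,
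\[
\|\Phi(y)\|_2^2\leq(\|py\|_2+\eps/3)^2\leq\eps+\sum_{b\in F'}|\langle y,b\rangle|^2 .
\]
Thus Proposition \ref{prop-sufficient} applies in both cases.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

The next proposition is the converse of Proposition \ref{prop-sufficient}. The convexity argument in its proof is modelled on Tessera's characterization of coarse embeddability \cite{Te09}.

\begin{prop}\label{prop-necessary}
In setting $\rm (T)$, assume that $\cG'\cap\bM_A=B\ovt A^\omega$. Then condition $(\ast_A)$ holds, and $F'$ can be chosen among the families $F_k$.
\end{prop}
\begin{proof}
Suppose that for some $F$ and $\eps$, no family $F_k$ works. Let $W_k\in\omega$ be the set of $n\geq k$ at which the requirement in $(\ast_A)$ fails for $F'=F_k$. These sets decrease and have empty intersection. Put
\[
\mathcal C_n=\Big\{\Phi\in\cD(M_n)\ \Big|\ \sum_{a\in F}\|\Phi(a_n)-a_n\|_2\leq\eps\Big\}.
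\]
This is a compact convex set containing $\id$.

Fix $n\in W_k\setminus W_{k+1}$. We claim that there is $x_n\in(M_n\ovt A)_1$ such that
\begin{equation}\label{eq-bad}
\|(\Phi\otimes\id)(x_n)\|_2^2>\eps+k^2\sum_{j\leq k}\big\|(\tau\otimes\id)((b^j_n)^*x_n)\big\|_2^2
\quad\text{for all }\Phi\in\mathcal C_n .
\end{equation}
When $A=\C$, this is the definition of $W_k$. When $A=L^\infty([0,1])$, consider the convex lower semicontinuous functions
\[
f_y(\Phi)=\|\Phi(y)\|_2^2-\eps-k^2\sum_{j\leq k}|\langle y,b^j_n\rangle|^2,\qquad y\in(M_n)_1 .
\]
The open sets $\{f_y>0\}$ cover $\mathcal C_n$. Take a finite subcover, given by $y_1,\ldots,y_m$. The set
\[
\{z\in\R^m\mid\text{there is }\Phi\in\mathcal C_n\text{ with }z_i\geq f_{y_i}(\Phi)\text{ for all }i\}
\]
is closed, convex and upward closed, and it does not contain $0$. Separating it from $0$, we find $t_i\geq0$ with $\sum_it_i=1$ such that $\sum_it_if_{y_i}>0$ on $\mathcal C_n$. Let $x_n$ be the step function that takes the value $y_i$ on an interval of length $t_i$. Then \eqref{eq-bad} holds, and the claim is proved.

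Put $x_n=0$ for $n\notin W_1$, and let $x=(x_n)_n\in\bM_A$. The left-hand side of \eqref{eq-bad} is at most $1$. Hence $\|(\tau\otimes\id)((b^j_n)^*x_n)\|_2\to0$ along $\omega$ for each $j$, and $x$ is orthogonal to $B\ovt A^\omega$.

By the assumption and Lemma \ref{lem-Dixmier}, there is a finite convex combination $\Theta$ of maps $\Ad(u)$, $u\in\cG$, such that $\|\Theta(x)\|_2^2<\eps$. Lift these unitaries to sequences of unitaries, and let $\Theta_n\in\cD(M_n)$ be the corresponding convex combinations. Since $\cG$ commutes with $F$, we have $\Theta_n\in\mathcal C_n$ for almost every $n$. Now \eqref{eq-bad} gives $\|\Theta(x)\|_2^2\geq\eps$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
Apply Propositions \ref{prop-sufficient} and \ref{prop-necessary}, with $A=\C$ for item (1) and with $A=L^\infty([0,1])$ for item (2).
\end{proof}

\section{Non-amenable factors with the bicommutant property}

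\subsection{Product type actions}\label{subsec-product}

Let $\Gamma$ be a countable group. We denote by $\mathcal P(\Gamma)$ the pointwise closure of the set of functions $g\mapsto\Re\langle\rho(g)\xi,\xi\rangle$, where $\rho$ is a finite-dimensional unitary representation and $\xi$ is a unit vector. We consider the following condition.
\begin{itemize}
\item[(H)] The finite-dimensional unitary representations separate the points of $\Gamma$, and $\mathcal P(\Gamma)\cap c_0(\Gamma)$ contains a sequence converging pointwise to $1$.
\end{itemize}
By items (1) and (2) of Lemma \ref{lem-AGS}, the function $e^{-t|\cdot|}$ belongs to $\mathcal P(\F_2)$ for every $t>0$. Hence $\F_2$ satisfies (H).

Assume that $\Gamma$ satisfies (H). Choose a countable family of finite-dimensional unitary representations that separates points and whose functions $\Re\langle\rho(\cdot)\xi,\xi\rangle$ are dense in $\mathcal P(\Gamma)$. Let $(C_i,\varphi_i)_{i\in I}$ be any countable family of matrix algebras with faithful states and state preserving $\Gamma$-actions, which includes the Clifford algebras of all these representations with their traces.

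We repeat each algebra infinitely many times. That is, we put $J=I\times\N$ and
\[
(P,\varphi)=\overline{\bigotimes_{(i,k)\in J}}(C_i,\varphi_i),\qquad M=P\rtimes_\alpha\Gamma ,
\]
where $\alpha$ is the product action. Extend $\varphi$ to $M$ by the canonical conditional expectation. Then $P_\varphi\subset M_\varphi$.

The action $\alpha$ is outer. Indeed, for $g\neq e$ there is an element $c$ of one of the Clifford algebras $C_i$ with $\alpha_g(c)\neq c$. Its copies $c_k$ at the places $(i,k)$ form a central sequence in $P_\varphi$, and $\|\alpha_g(c_k)-c_k\|_2$ is a nonzero constant. Thus $M$ is a factor.

For a finite set $S\subset J$, let $P_S\subset P$ be the tensor product over $S$, and write $E_S$ for the conditional expectation from $P$ onto $P_S$.

\begin{prop}\label{prop-inner}
For every finite set $S\subset J$ and every $f\in\mathcal P(\Gamma)$, there is $\Phi_{S,f}\in\cD(M)$ such that
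\[
\Phi_{S,f}(au_g)=f(g)E_S(a)u_g\quad\text{for all }a\in P,\ g\in\Gamma .
\]
\end{prop}
\begin{proof}
Since $\cD(M)$ is compact, it suffices to treat a dense set of functions $f$. By \eqref{eq-Clifford}, we may therefore assume that $f(g)=\tau(v_0\alpha_g(v_0))$ for a self-adjoint unitary $v_0$ in one of the Clifford algebras $C_{i_0}$.

Let $T\subset J$ be a finite set containing $S$. Choose an injection $j\mapsto j'$ from $T\setminus S$ into $J\setminus T$ that preserves the first coordinate, and let $T'$ be its image. Let $w\in P$ be the product, over $j\in T\setminus S$, of the flip unitaries between the places $j$ and $j'$.

The flip unitary in $C_i\otimes C_i$ commutes with $z\otimes z$ for every $z\in C_i$. Taking for $z$ the density of $\varphi_i$, we get $w\in P_\varphi$. Taking for $z$ a unitary implementing $\alpha_g$ on $C_i$, we get $\alpha_g(w)=w$. Moreover, for $a\in P_T$ we have
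\[
waw^*\in P_{S\cup T'}\quad\text{and}\quad E_T(waw^*)=E_S(a).
\]

Next let $v\in P_\varphi$ be the copy of $v_0$ at a place $(i_0,k)$ outside $T\cup T'$. For $a\in P_T$ and $g\in\Gamma$,
\[
\Ad(vw)(au_g)=(waw^*)\,v\alpha_g(v)\,u_g .
\]
Since $\varphi$ is an invariant product state, we obtain, for all $a,b\in P_T$ and $g,h\in\Gamma$,
\begin{align*}
\langle\Ad(vw)(au_g),bu_h\rangle
&=\delta_{g,h}\,\varphi(b^*waw^*)\,\varphi(v\alpha_g(v))\\
&=\langle f(g)E_S(a)u_g,bu_h\rangle .
\end{align*}
As $T$ increases to $J$, any cluster point of the maps $\Ad(vw)\in\cD(M)$ has the required form.
\end{proof}

\begin{thm}\label{thm-product}
The factor $M=P\rtimes\Gamma$ satisfies $(M_\omega)'\cap M^\omega=M$. If all the states $\varphi_i$ are traces, then $M\subset M^\omega$ has the stable bicommutant property.
\end{thm}
\begin{proof}
Take finite sets $S_j$ increasing to $J$, and functions $f_j\in\mathcal P(\Gamma)\cap c_0(\Gamma)$ converging pointwise to $1$. On $L^2(M)=L^2(P)\otimes\ell^2(\Gamma)$, the map $\Phi_{S_j,f_j}$ is the tensor product of the finite rank projection onto $L^2(P_{S_j})$ and the multiplication by $f_j$. These operators are compact and converge strongly to $1$. We conclude by Corollary \ref{cor-compact} with $B=M$.
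\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
Apply Theorem \ref{thm-product} to $\Gamma=\F_2$, using only the Clifford algebras. Then $P\simeq R$, and the $\rm II_1$ factor $M=R\rtimes\F_2$ has the required property. It is not amenable, because it contains $L\F_2$.

Let $0<\lambda<1$. Add to the family $(C_i,\varphi_i)$ a copy of $\M_2$ with the trivial action and the state with density $(1+\lambda)^{-1}\operatorname{diag}(1,\lambda)$. The crossed product becomes $M\ovt R_\lambda$, where $R_\lambda$ is the Powers factor. It is a non-amenable factor of type $\rm III_\lambda$, and Theorem \ref{thm-product} applies to it. Adding two such algebras, with parameters $\lambda,\mu$ such that $\log\lambda/\log\mu$ is irrational, gives type $\rm III_1$.

Finally, we have $(M\ovt\B(\ell^2))^\omega=M^\omega\ovt\B(\ell^2)$ by \cite[Lemma 2.8]{MT16}. The relative commutant of $M\ovt\B(\ell^2)$ in this algebra is $(M'\cap M^\omega)\otimes1$, whose relative commutant is $M\ovt\B(\ell^2)$. This gives type $\rm II_\infty$.
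\end{proof}

\subsection{Examples}

\begin{exa}
Condition (H) passes to subgroups and to finite direct products. It holds for every countable group with the Haagerup property whose full $C^*$-algebra is residually finite-dimensional, since the states coming from finite-dimensional representations are then dense \cite{EL92}. This covers surface groups \cite{LS04}.

If $\Gamma$ is in addition biexact, then $M=P\rtimes\Gamma$ is solid relative to $P$ by \cite[Theorem E]{Is25}, whatever the type of $P$. In particular, the factors in Theorem \ref{thmA} are not tensor products of two non-amenable factors.
\end{exa}

\begin{exa}\label{exa-group}
We construct a non-amenable ICC group $\Lambda$ such that $L\Lambda\subset(L\Lambda)^\omega$ has the stable bicommutant property. Take $G_n$ and $\ell_n$ from Lemma \ref{lem-AGS}. Put $J=\N\times\N$ and $X=\bigsqcup_{(n,k)\in J}G_n$, and let $\F_2$ act on $X$ by left translation. Let $\Sigma$ be the group of finitely supported permutations of $J$ that preserve the first coordinate. It acts on $X$ by permuting the copies. Define
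\[
\Lambda=\Big(\bigoplus_X\Z/2\Z\Big)\rtimes(\F_2\times\Sigma),
\]
and let $p\colon\Lambda\to\F_2$ be the quotient map. An element outside the subgroup $\F_2$ has infinitely many conjugates under $\Sigma$. A nontrivial element of $\F_2$ moves infinitely many points of $X$, so it has infinitely many conjugates under $\bigoplus_X\Z/2\Z$. Thus $\Lambda$ is ICC.

For a finite set $S\subset J$, let $\Lambda_S$ be the subgroup generated by $\F_2$, the copies of $\Z/2\Z$ lying over $S$, and the permutations in $\Sigma$ supported in $S$. It contains $\F_2$ with finite index. Given $T\supset S$, choose $j\mapsto j'$ as in the proof of Proposition \ref{prop-inner}, and let $w\in\Sigma$ be the product of the transpositions $(j\ j')$. For $g\in\Lambda_T$, we have $wgw^{-1}\in\Lambda_T$ only if $g\in\Lambda_S$, and then $wgw^{-1}=g$.

Fix $n$ and $t>0$. Taking the square root of the real positive matrix $(e^{-t\ell_n(x^{-1}y)})_{x,y}$, we find a real unit vector $\xi\in\ell^2(G_n)$ with coefficient $e^{-t\ell_n}$. Choose $m$ copies of $G_n$ in $X$ outside $T\cup T'$. Let $z_{x,r}\in L\Lambda$, for $x\in G_n$ and $1\leq r\leq m$, be the corresponding independent signs. With the convention $\sgn(0)=1$, put
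\[
v=\sgn\Big(m^{-1/2}\sum_{x,r}\xi(x)z_{x,r}\Big).
\]
For $g,h\in\Lambda_T$, we have
\[
\langle\Ad(vu_w)(u_g),u_h\rangle=\delta_{g,h}\,1_{\Lambda_S}(g)\,\tau(vu_{p(g)}vu_{p(g)}^*).
\]
Standard jointly Gaussian variables with correlation $s$ have signs with correlation $\frac2\pi\arcsin s$. Hence, by the central limit theorem, the trace above tends to $\frac2\pi\arcsin e^{-t\ell_n(q_n(p(g)))}$ as $m\to\infty$. Letting $T\nearrow J$ and $n\to\infty$, we see that $\cD(L\Lambda)$ contains the Fourier multiplier with symbol
\[
g\mapsto1_{\Lambda_S}(g)\,\tfrac2\pi\arcsin e^{-t|p(g)|}.
\]
These symbols lie in $c_0(\Lambda)$ and converge pointwise to $1$ as $S\nearrow J$ and $t\to0$. So Corollary \ref{cor-compact} applies.
\end{exa}

\section{Free group factors in ultraproducts}

\subsection{Finite quotients}

For a finite group $G$, put $D(G)=\Cl(\ell^2(G))\rtimes G$, where $G$ acts through its left regular representation. We equip $D(G)$ with its canonical trace. It contains $LG$, and it has a trace preserving embedding into the matrix algebra $\Cl(\ell^2(G))\otimes\B(\ell^2(G))$.

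\begin{lem}\label{lem-finite}
Let $N$ be a finite factor with a trace preserving embedding $D(G)\subset N$, and let $f$ be a real positive definite function on $G$. Then $\cD(N)$ contains the map
\[
y\mapsto\sum_{h\in G}f(h)\langle y,u_h\rangle u_h .
\]
\end{lem}
\begin{proof}
A finite-dimensional unital subalgebra of a factor equals its relative bicommutant. Thus $E_{LG}\in\cD(N)$ by Lemma \ref{lem-Dixmier}, applied to $Q=(LG)'\cap N$. Since $G$ is finite, $f$ is the coefficient of a unit vector $\xi\in\ell^2(G)$. By \eqref{eq-Clifford}, the map in the statement is $E_{LG}\circ\Ad(c(\xi))\circ E_{LG}$.
\end{proof}

Let $\Gamma$ be a group with a finite generating set $S$, and let $q_n\colon\Gamma\to G_n$ be finite quotients. For $0<\eps<1$, let $r_n(\eps)$ be the least integer $r\geq0$ for which there is a real positive definite function $f$ on $G_n$ with
\[
f(q_n(s))\geq1-\eps\quad(s\in S),\qquad |f(h)|\leq\eps\quad(|h|>r).
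\]
The constant function $1$ shows that $r_n(\eps)$ is at most the diameter of $G_n$.

\begin{prop}\label{prop-box}
Assume that each $g\neq e$ satisfies $q_n(g)\neq e$ for almost every $n$. Let $M_n$ be finite factors with trace preserving embeddings $D(G_n)\subset M_n$, and embed $L\Gamma\subset\bM$ by $u_g\mapsto(u_{q_n(g)})_n$. This inclusion has the stable bicommutant property if and only if
\[
\lim_{n\to\omega}r_n(\eps)<\infty\quad\text{for all }0<\eps<1 .
\]
\end{prop}
\begin{proof}
Suppose that the limits are finite. Let $0<\delta<1$ and put $r=\lim_{n\to\omega}r_n(\delta)$. Choose functions $f_n$ as in the definition of $r_n(\delta)$, and let $\Phi_n\in\cD(M_n)$ be the maps given by Lemma \ref{lem-finite}. For almost every $n$ and all $y\in(M_n)_1$,
\[
\|\Phi_n(y)\|_2^2=\sum_{h\in G_n}f_n(h)^2|\langle y,u_h\rangle|^2
\leq\delta^2+\sum_{g\in\Gamma,\ |g|\leq r}|\langle y,u_{q_n(g)}\rangle|^2 .
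\]
Since $(1-f_n)^{1/2}$ is subadditive, we have $1-f_n(q_n(g))\leq|g|^2\delta$. By linearity and density, $\lim_{n\to\omega}\|\Phi_n(a_n)-a_n\|_2$ tends to $0$ with $\delta$ for each $a\in L\Gamma$. Now Theorem \ref{thmB}(2) applies.

Conversely, assume the stable bicommutant property. Apply Proposition \ref{prop-necessary} to $F=\{u_s\mid s\in S\}$ and $\eps^2$, taking for $(b^j)_j$ an enumeration of the unitaries $u_g$. We obtain maps $\Phi_n$ and a family $F'$ consisting of multiples of finitely many $u_g$. Let $r$ be the largest length of these elements $g$. The function
\[
f_n(h)=\Re\langle\Phi_n(u_h),u_h\rangle
\]
is positive definite. Indeed, $\langle\Ad(v)(u_h),u_h\rangle=\langle v,u_hvu_h^*\rangle$ is positive definite for every unitary $v$, and this passes to convex combinations and limits. By \eqref{eq-main}, we have $f_n(q_n(s))\geq1-\eps$ for $s\in S$, and $|f_n(h)|\leq\|\Phi_n(u_h)\|_2\leq\eps$ for $|h|>r$. Thus $r_n(\eps)\leq r$ for almost every $n$.
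\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\begin{proof}[\bf Proof of Theorem \ref{thmC}]
(1) Let $q_k\colon\F_2\to G_k$ be as in Lemma \ref{lem-AGS}. Given $0<\eps<1$, choose $t>0$ with $e^{-t}\geq1-\eps$, and then an integer $r\geq1$ with $e^{-tr}\leq\eps$. The function $e^{-t\ell_k}$ shows that $r_k(\eps)\leq r$ for all $k\geq r$.

Put $d_k=2^{|G_k|}|G_k|$, so that $D(G_k)\subset\M_{d_k}$. We can choose integers $k(n)$ and projections $p_n\in M_n$ such that $k(n)\to\infty$ and $\tau(p_n)\to1$ along $\omega$, and such that $p_nM_np_n$ contains a unital copy of $\M_{d_{k(n)}}$ for almost every $n$. Indeed, if $M_n$ is of type $\rm II_1$, take $k(n)=n$ and $p_n=1$. If $M_n=\M_m$, take for $k(n)$ the largest $k$ with $kd_k\leq m$, and let the rank of $p_n$ be the largest multiple of $d_{k(n)}$ not exceeding $m$.

Replacing $M_n$ by $p_nM_np_n$ changes neither $\bM$ nor $\bM_A$. The conclusion follows from Proposition \ref{prop-box}, applied to the quotients $q_{k(n)}$.

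(2) Any two trace preserving embeddings of a finite-dimensional algebra into $R$ are unitarily conjugate. Hence each embedding $LG_n\subset R$ extends to $D(G_n)$. By Proposition \ref{prop-box}, the stable bicommutant property holds for every free ultrafilter if and only if $\sup_nr_n(\eps)<\infty$ for all $\eps$. This is a standard reformulation of uniform coarse embeddability, and we recall the argument.

If $\theta_n$ are uniformly coarse embeddings, then
\[
\psi_n(h)=\frac1{|G_n|}\sum_{x\in G_n}\|\theta_n(xh)-\theta_n(x)\|^2
\]
is conditionally negative definite. Uniformly in $n$, it is bounded on $q_n(S)$ and tends to infinity with $|h|$. The functions $e^{-t\psi_n}$, for small $t$, give $\sup_nr_n(\eps)<\infty$.

Conversely, let $f_{n,j}$ realize $r_n(4^{-j})$ and put $\psi_n=\sum_{j\geq1}2^j(1-f_{n,j})$. Then $\psi_n\leq1$ on $q_n(S)$, and $\psi_n(h)\geq2^{j-1}$ whenever $|h|>\sup_mr_m(4^{-j})$. Writing $\psi_n(x^{-1}y)=\|\theta_n(x)-\theta_n(y)\|^2$, we obtain uniformly coarse embeddings $\theta_n$.
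\end{proof}

\section{The Haagerup property}

A separable $\rm II_1$ factor $B$ has the \emph{Haagerup property} if there are trace preserving ucp maps on $B$ that are compact on $L^2(B)$ and converge to $\id$ pointwise in $\|\cdot\|_2$ \cite{Jo02}. Ding, Kunnawalkam Elayavalli and Peterson \cite{DKP23} proved that, for $\rm II_1$ factors, this is equivalent to the compact approximation property of Anantharaman-Delaroche \cite{AD95}. In particular, instead of compactness on $L^2(B)$, it is enough that each map sends $(B)_1$ to a $\|\cdot\|_2$-precompact set.

\subsection{Dilation of compact maps}

\begin{lem}\label{lem-dilation}
Let $B$ be a separable $\rm II_1$ factor with the Haagerup property. Then there are a separable $\rm II_1$ factor $M\supset B$ and maps $\Phi_j\in\cD(M)$ as in Corollary \ref{cor-compact}.
\end{lem}
\begin{proof}
Take trace preserving ucp maps $\Psi_j\to\id$ that are compact on $L^2(B)$. After replacing $\Psi_j$ by $\Psi_j^*\Psi_j$, we may assume that $\tau(\Psi_j(x)y)=\tau(x\Psi_j(y))$ for all $x,y\in B$.

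We use Shlyakhtenko's $B$-valued semicircular system \cite{Sh99} with diagonal covariance $(\Psi_j)_j$. It is a separable tracial von Neumann algebra $M_0$, generated by $B$ and elements $s_j=L_j+L_j^*$ acting on a Fock module over $B$. The creation operators satisfy $L_j^*xL_j=\Psi_j(x)$ for $x\in B$, and $E_B$ is given by the vacuum vector $\Omega$.

Define polynomials by $U_0=1$, $U_1(t)=t$ and $U_{k+1}(t)=tU_k(t)-U_{k-1}(t)$. They form an orthonormal basis for the standard semicircle law. Since $L_j^*L_j=1$ and $L_j^*\Omega=0$, induction gives $U_k(s_j)\Omega=L_j^k\Omega$. Hence
\[
E_B(U_k(s_j)\,x\,U_l(s_j))=\delta_{k,l}\Psi_j^k(x)\quad\text{for all }x\in B .
\]
In particular, $s_j$ has the standard semicircle law. Expand the odd function $\sgn$ in this basis as $\sum_{k\geq1}t_kU_k$, where $t_k\in\R$ and $\sum_kt_k^2=1$. The self-adjoint unitary $v_j=\sgn(s_j)$ then satisfies
\[
E_B(v_jxv_j)=\sum_{k\geq1}t_k^2\Psi_j^k(x)\quad\text{for all }x\in B .
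\]
The right-hand side is a norm convergent sum of compact operators on $L^2(B)$. By dominated convergence, it tends strongly to $1$ as $j\to\infty$.

Now put $M=M_0*_B(B\ovt R)$. No corner of $1\otimes R$ embeds into $B$ inside $B\ovt R$. Therefore \cite[Theorem 1.1]{IPP08} gives $(1\otimes R)'\cap M\subset B\ovt R$, so that $(1\otimes R)'\cap M=B$. It follows that $M$ is a factor, and that $E_B\in\cD(M)$ by Lemma \ref{lem-Dixmier}. The maps $\Phi_j=E_B\circ\Ad(v_j)\circ E_B$ have the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

\begin{proof}[\bf Proof of Theorem \ref{thmD}]
$(1)\Rightarrow(2)$ Combine Lemma \ref{lem-dilation} with Corollary \ref{cor-compact}(1).

$(2)\Rightarrow(3)$ This is immediate.

$(3)\Rightarrow(1)$ Let $B\subset\bM$ have the stable bicommutant property. Given a finite set $F\subset B$ and $\eps>0$, take $F'$ and maps $\Phi_n$ as in Theorem \ref{thmB}(2). The formula $\Psi(y)=E_B((\Phi_n(y_n))_n)$ defines a trace preserving ucp map on $B$ such that
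\begin{equation}\label{eq-approx}
\max_{a\in F}\|\Psi(a)-a\|_2\leq\eps,\qquad
\|\Psi(y)\|_2^2\leq\eps+\sum_{b\in F'}|\langle y,b\rangle|^2\quad(y\in(B)_1).
\end{equation}

We compose such maps to remove the error term in the second inequality. Fix $F$ and $\eps$, and put $\Theta_0=\id$. Inductively, let $\Psi_m$ satisfy \eqref{eq-approx} for the set $\Theta_{m-1}(F)$ and the number $2^{-m}\eps$, and put $\Theta_m=\Psi_m\circ\Theta_{m-1}$. Let $\Theta$ be a point $\sigma$-weak cluster point of $(\Theta_m)_m$. It is a trace preserving ucp map, and
\[
\max_{a\in F}\|\Theta(a)-a\|_2\leq\eps,\qquad
\|\Theta(y)\|_2\leq\|\Theta_m(y)\|_2\quad(y\in B,\ m\geq1).
\]

Let $(y_i)_i$ be a net in $(B)_1$ converging $\sigma$-weakly to $0$. The same is true of $(\Theta_{m-1}(y_i))_i$, so \eqref{eq-approx} gives
\[
\limsup_i\|\Theta(y_i)\|_2^2\leq\limsup_i\|\Psi_m(\Theta_{m-1}(y_i))\|_2^2\leq2^{-m}\eps
\]
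for every $m$. Hence $\Theta$ is continuous on $(B)_1$ from the $\sigma$-weak topology to $\|\cdot\|_2$, and $\Theta((B)_1)$ is $\|\cdot\|_2$-compact. Since $F$ and $\eps$ are arbitrary, $B$ has the Haagerup property by \cite{DKP23}.
\end{proof}

\begin{rem}\label{rem-every}
A separable $\rm II_1$ factor $B$ is amenable if and only if \emph{every} embedding of $B$ into an ultraproduct of finite factors has the bicommutant property. One implication is Popa's theorem. For the other, suppose that $B$ is not amenable, and embed it into $\M_2\otimes(B\ovt B)^\omega$ by $b\mapsto\operatorname{diag}(b\otimes1,1\otimes b)$. A nonzero off-diagonal entry of an element of the relative commutant would give almost central vectors in the coarse $B$-bimodule. This is impossible by \cite{Co76}. Hence $\operatorname{diag}(1,0)$ belongs to the relative bicommutant, although it does not belong to $B$.
\end{rem}

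{\small
\begin{thebibliography}{CCJJV01}
\bibitem[AD95]{AD95} C. Anantharaman-Delaroche, \emph{Amenable correspondences and approximation properties for von Neumann algebras}. Pacific J. Math. \textbf{171} (1995), 309--341.
\bibitem[AH14]{AH14} H. Ando and U. Haagerup, \emph{Ultraproducts of von Neumann algebras}. J. Funct. Anal. \textbf{266} (2014), 6842--6913.
\bibitem[AG\v S12]{AGS12} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}. Geom. Funct. Anal. \textbf{22} (2012), 22--36.
\bibitem[CCJJV01]{CCJJV01} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property}. Progr. Math. \textbf{197}, Birkh\"auser, 2001.
\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}. Ann. of Math. \textbf{104} (1976), 73--115.
\bibitem[DKP23]{DKP23} C. Ding, S. Kunnawalkam Elayavalli and J. Peterson, \emph{Properly proximal von Neumann algebras}. Duke Math. J. \textbf{172} (2023), 2821--2894.
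\bibitem[EL92]{EL92} R. Exel and T. Loring, \emph{Finite-dimensional representations of free product $C^*$-algebras}. Internat. J. Math. \textbf{3} (1992), 469--476.
\bibitem[Ha87]{Ha87} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $\rm III_1$}. Acta Math. \textbf{158} (1987), 95--148.
\bibitem[HM26]{HM26} C. Houdayer and A. Marrakchi, \emph{The classification of flows on $\rm II_1$ factors and Connes' bicentralizer problem}. arXiv:2609.11462.
\bibitem[IPP08]{IPP08} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}. Acta Math. \textbf{200} (2008), 85--153.
\bibitem[Is25]{Is25} Y. Isono, \emph{Weak relative Dixmier property and Popa's intertwining technique for type $\rm III$ subfactors}. arXiv:2508.17592.
\bibitem[Jo02]{Jo02} P. Jolissaint, \emph{Haagerup approximation property for finite von Neumann algebras}. J. Operator Theory \textbf{48} (2002), 549--571.
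\bibitem[LS04]{LS04} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}. Contemp. Math. \textbf{347} (2004), 173--189.
\bibitem[Ma21]{Ma21} A. Marrakchi, \emph{On the weak relative Dixmier property}. Proc. Lond. Math. Soc. \textbf{122} (2021), 118--123.
\bibitem[MT16]{MT16} T. Masuda and R. Tomatsu, \emph{Rohlin flows on von Neumann algebras}. Mem. Amer. Math. Soc. \textbf{244} (2016), no.~1153.
\bibitem[Oc85]{Oc85} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}. Lecture Notes in Math. \textbf{1138}, Springer, 1985.
\bibitem[Po14]{Po14} S. Popa, \emph{Independence properties in subalgebras of ultraproduct $\rm II_1$ factors}. J. Funct. Anal. \textbf{266} (2014), 5818--5846.
\bibitem[Ri08]{Ri08} \'E. Ricard, \emph{A Markov dilation for self-adjoint Schur multipliers}. Proc. Amer. Math. Soc. \textbf{136} (2008), 4365--4372.
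\bibitem[Sc63]{Sc63} J. Schwartz, \emph{Two finite, non-hyperfinite, non-isomorphic factors}. Comm. Pure Appl. Math. \textbf{16} (1963), 19--26.
\bibitem[Sh99]{Sh99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}. J. Funct. Anal. \textbf{166} (1999), 1--47.
\bibitem[Te09]{Te09} R. Tessera, \emph{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}. J. Topol. Anal. \textbf{1} (2009), 87--100.
\bibitem[Zh26]{Zh26} S. Zhou, \emph{A Poisson boundary solution to Connes' bicentralizer conjecture and Kadison's problem on MASA}. arXiv:2611.24787.
\end{thebibliography}
}

\end{document}
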